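\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\YD}{\mathcal{YD}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ot}{\otimes}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vect}{Vec}

\numberwithin{equation}{section}
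\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Pointed Majid algebras]{Pointed Majid Algebras over Abelian Groups\\ and Groups of Odd Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to twist equivalence all finite-dimensional pointed Majid algebras whose group of group-like elements is abelian or of odd order. No grading and no condition on the generators is assumed. In particular, this classifies the pointed finite tensor categories of odd Frobenius--Perron dimension.
\end{abstract}

\maketitle

\section{Introduction}

Majid algebras, or coquasi-Hopf algebras, differ from Hopf algebras in that their multiplication is associative only up to an associator. The comodule categories of the finite-dimensional pointed ones are exactly the pointed finite tensor categories. Following the lifting method of Andruskiewitsch and Schneider \cite{as}, one tries to classify them in two stages. The first is to find the coradically graded algebras. The second is to find their liftings, that is, all algebras with a given associated graded algebra.

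Over abelian groups the first stage is finished. Huang and Yang \cite[Theorem 5.3]{hy} classified the quasi-quantum linear spaces, which are the graded algebras with quasi-commuting skew-primitive generators. Huang, Liu, Yang and Ye \cite{hlyy1,hlyy2} then removed the conditions on the generators; see also \cite{ag}. As far as we know, the second stage has been carried out only in special cases, notably for groups of prime order \cite{eg} and for cyclic groups of order prime to $210$ \cite{an1}. More is known for Hopf algebras. Angiono and Garc\'ia Iglesias \cite{agi} proved that every lifting over an abelian group is a cocycle deformation, and Andruskiewitsch, Heckenberger and Vendramin \cite{ahv} treated groups of odd order. A proof that finite-dimensional pointed Hopf algebras are generated in degree one was recently proposed in \cite{asc}; it is not used here.

The purpose of this paper is to complete the second stage for all abelian groups, and both stages for all groups of odd order. The ground field $\kk$ is algebraically closed of characteristic zero. Let $M$ be a finite-dimensional pointed Majid algebra with coradical $(\kk G,\Phi)$, where $G$ is abelian or of odd order. Our main result, Theorem \ref{main}, says that
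\begin{equation}
M \text{ is twist equivalent to } \cB(V)\#\kk G,
\end{equation}
where $V$ is a twisted Yetter--Drinfeld module whose support generates an abelian group and whose Dynkin diagram is given by Heckenberger's list \cite{h1}. The triple $(G,\Phi,V)$, up to its natural equivalence, is a complete invariant of the twist class of $M$. It follows that the generation conjecture of Etingof, Gelaki, Nikshych and Ostrik \cite[Conjecture 5.11.10]{egno}, proved for abelian groups in \cite{hlyy2}, holds for groups of odd order.

The proof has three steps. First we show that the obstructions to twisting $M$ into $\gr M$ lie in the third Gerstenhaber--Schack cohomology group of a braided Hopf algebra. This builds on \cite{eg,abm,aam}, where an associator is removed degree by degree if a Hochschild cohomology group vanishes, and on \cite{akm}, where deformations without associator are treated. Secondly, we prove that the obstruction group vanishes for every finite-dimensional Nichols algebra of diagonal type. The point is that this group is invariant under the Weyl groupoid. Hence the degree of an obstruction can be moved either to a multiple of a simple root, where a direct check applies, or to a position already excluded by \cite{akm}. No syzygies have to be computed beyond rank one. Thirdly, we show that over groups of odd order only diagonal type occurs. For this we adapt to nontrivial associators a criterion of Heckenberger and Schneider \cite{hs1} and the method of reduction modulo a prime from \cite{hmv,ahv}.

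The paper is arranged as follows. Section 2 fixes notation and states the known results that we need. Sections 3, 4 and 5 contain the three steps. The classification is given in Section 6.

\section{Preliminaries}
This section collects facts about Majid algebras and Nichols algebras. All Majid algebras are finite-dimensional. We use \cite{egno} for tensor categories and suppress their associativity constraints.

\subsection{Pointed Majid algebras}
Let $G$ be a finite group and $\Phi$ a normalized $3$-cocycle on it. We write $\cZ(G,\Phi)$ for ${}^{\kk G}_{\kk G}\YD^\Phi$, the center of the category $\Vect_G^\Phi$ of $(\kk G,\Phi)$-comodules. It is a braided fusion category. Its objects are $G$-graded, and the braiding maps $U_g\ot W_h$ onto $W_{ghg^{-1}}\ot U_g$. Put $\supp V=\{g\mid V_g\ne0\}$, and let $G_V$ be the normal subgroup generated by $\supp V$. For a subgroup $H$, the space $V_H=\bigoplus_{h\in H}V_h$ is an object of $\cZ(H,\Phi)$. The Nichols algebra $\cB(V)$ is the direct sum of the images of the quantum symmetrizers on the powers $V^{\ot n}$. If it is finite-dimensional, then so is the Nichols algebra of every subobject of $V_H$.

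Let $M$ be a pointed Majid algebra with coradical $(\kk G,\Phi)$. Then $\gr M\cong R\#\kk G$ for a connected coradically graded Hopf algebra $R$ in $\cZ(G,\Phi)$, see \cite{ap,hy}. We call $R$ the \emph{diagram} of $M$ and $V=R(1)$ its \emph{infinitesimal braiding}. The subalgebra of $R$ generated by $V$ is $\cB(V)$.

Two Majid algebras $M,M'$ are twist equivalent if and only if their comodule categories are tensor equivalent \cite[Theorem 2.2]{ns}. A twist does not change the coradical filtration, and its restriction to $G\times G$ twists $\gr M$ into $\gr M'$. So in this situation there is a tensor equivalence $\Vect_G^\Phi\to\Vect_{G'}^{\Phi'}$ which carries the diagram of $M$ to that of $M'$.

\begin{theorem}[{\cite[Theorems 0.1 and 0.2]{hlyy2}}]\label{graded}
Let $G$ be abelian.
\begin{enumerate}
\item The diagram of a pointed Majid algebra with coradical $(\kk G,\Phi)$ is a Nichols algebra.
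\item If $V\in\cZ(G,\Phi)$, $G_V=G$ and $\dim\cB(V)<\infty$, then $V$ is a direct sum of one-dimensional objects.
\end{enumerate}
\end{theorem}

\subsection{Nichols algebras of diagonal type}
Let $\Lambda$ be a free abelian group with basis $\alpha_1,\dots,\alpha_\theta$. The \emph{height} of an element is the sum of its coordinates. Let $\chi$ be a bicharacter of $\Lambda$ whose values are roots of unity, and put $q_{ij}=\chi(\alpha_i,\alpha_j)$. Denote by $\cV_\chi$ the category of finite-dimensional $\Lambda$-graded spaces braided by $\chi$, and by $\kk_\beta$ its simple object of degree $\beta$. Let $\cB_\chi$ be the Nichols algebra of $\bigoplus_i\kk_{\alpha_i}$, with generators $x_i$. Assume that it is finite-dimensional, so that $q_{ii}\neq1$ for all $i$. For $j\ne i$ put
\begin{equation}\label{cartan}
m_{ij}=\min\{n\ge0\mid (1+q_{ii}+\dots+q_{ii}^n)(1-q_{ii}^nq_{ij}q_{ji})=0\}.
\end{equation}
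The reflection $s_i$ is defined by $s_i\alpha_i=-\alpha_i$ and $s_i\alpha_j=\alpha_j+m_{ij}\alpha_i$, and we put $r_i\chi=\chi\circ(s_i\times s_i)$.

The double $U(\chi)$ is generated by elements $E_i$ and $F_i$, subject to the relations of $\cB_\chi$ and of its dual respectively, and by commuting invertible elements $K_\beta,L_\beta$ which depend multiplicatively on $\beta\in\Lambda$. It is $\Lambda$-graded, with $\deg E_i=-\deg F_i=\alpha_i$. The remaining relations are $[E_i,F_j]=\delta_{ij}(K_{\alpha_i}-L_{\alpha_i})$, together with $K_\beta yK_\beta^{-1}=\chi(\beta,\mu)y$ and $L_\beta yL_\beta^{-1}=\chi(\mu,\beta)^{-1}y$ for $y$ of degree $\mu$.

Let $\Omega_n(\chi)\subset\Lambda$ be the set of degrees which occur in $\Tor_n^{\cB_\chi}(\kk,\kk)$. Thus $\Omega_0=\{0\}$, $\Omega_1=\{\alpha_1,\dots,\alpha_\theta\}$, and $\Omega_2$ is the set of degrees of a minimal system of relations. Elements of $\Omega_n$ have nonnegative coordinates and height at least $n$. Bicharacters with the same quadratic form $\beta\mapsto\chi(\beta,\beta)$ give Nichols algebras which differ by a $2$-cocycle on $\Lambda$. Hence $\dim\cB_\chi$ and $\Omega_n(\chi)$ depend only on this form. The graded dual of $\cB_\chi$ is a Nichols algebra with the same form, so $\Omega_n(\chi)$ is also the set of degrees in the $n$-th cohomology of the cobar complex of $\cB_\chi$.

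\begin{theorem}\label{diag}
Assume that $\dim\cB_\chi<\infty$.
\begin{enumerate}
\item \cite[Chapters 14 and 15]{hs2} Each $\cB_{r_i\chi}$ is finite-dimensional, and $r_i\chi$ has the same $i$-th reflection as $\chi$. There is a sequence of successive reflections whose composite maps $\{\alpha_1,\dots,\alpha_\theta\}$ onto $\{-\alpha_1,\dots,-\alpha_\theta\}$.
\item \cite[Theorem 6.11]{h2} There is an algebra isomorphism $U(\chi)\to U(r_i\chi)$ which maps degree $\beta$ to degree $s_i\beta$, and sends $K_\beta,L_\beta$ to $K_{s_i\beta},L_{s_i\beta}$.
\item \cite[Section 6]{akm} There are no $\beta\in\Omega_2(\chi)$ and $k$ such that $\chi(\beta,-)=\chi(\alpha_k,-)$ and $\chi(-,\beta)=\chi(-,\alpha_k)$.
\end{enumerate}
\end{theorem}

Part (3) says that no minimal relation has the Yetter--Drinfeld type of a generator. It rests on Angiono's presentation \cite{an2}.

\subsection{Reflections in braided categories}
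The following theorem is due to Andruskiewitsch, Heckenberger and Schneider \cite{ahs} for Yetter--Drinfeld modules over Hopf algebras, and to Li \cite{li1} in general. We need it only in Section 5.

\begin{theorem}\label{refl}
Let $X,Y$ be simple objects of an abelian rigid braided category such that $\cB(X\oplus Y)$ is finite. Let $K$ be the algebra of coinvariants of $\cB(X\oplus Y)\to\cB(X)$, and let $Y'$ be the last nonzero object of the form $(\ad X)^n(Y)$. Then $Y'$ is simple, and there are isomorphisms of objects
\[
\cB(X\oplus Y)\cong K\ot\cB(X),\qquad \cB(X^*\oplus Y')\cong K\ot\cB(X^*).
\]
\end{theorem}

\section{Liftings and bialgebra cohomology}
In this section $M$ is a pointed Majid algebra with coradical $(\kk G,\Phi)$ and diagram $R$, and the finite group $G$ is arbitrary. Put $\cS=\Vect_G^\Phi$ and $\cZ=\cZ(G,\Phi)$. The aim is a cohomological condition under which $M$ is a twist of $\gr M$.

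\subsection{The Gerstenhaber--Schack complex}
Let $B$ be a Hopf algebra in a semisimple braided tensor category $\cD$. The tensor powers of $B$ carry diagonal left and right actions $\lambda,\rho$ and codiagonal left and right coactions $\delta_l,\delta_r$. For $r,s\ge0$ and $f\in C^{r,s}(B)=\Hom_\cD(B^{\ot r},B^{\ot s})$ put
\begin{align*}
\partial^hf&=\lambda(\id\ot f)+\sum_{i=1}^r(-1)^if\,m^{(i)}+(-1)^{r+1}\rho(f\ot\id),\\
\partial^cf&=(\id\ot f)\delta_l+\sum_{j=1}^s(-1)^j\Delta^{(j)}f+(-1)^{s+1}(f\ot\id)\delta_r,
\end{align*}
where $m^{(i)}$ multiplies the factors $i$ and $i+1$, and $\Delta^{(j)}$ comultiplies the factor $j$. This is the bicomplex of \cite{gs}, in the braided form of \cite[Section 2]{akm}. We keep the edges $r=0$ and $s=0$. The cohomology of the total differential $\partial=\partial^h+(-1)^r\partial^c$ is denoted by $\HH^n(B)$.

Let $T\in\cD$ be transparent, that is, $c_{X,T}c_{T,X}=\id$ for all $X$. The same formulas, with $T$ moved to the right by the braiding, define a bicomplex $C^{r,s}(B,T)=\Hom_\cD(B^{\ot r},B^{\ot s}\ot T)$ with cohomology $\HH^n(B,T)$. The normalized subcomplex, in which $B$ is replaced by $B^+=\ker\e$, has the same cohomology. For ordinary Hopf algebras the next lemma is due to Taillefer \cite{t}.

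\begin{lemma}\label{ext}
Give $T$ the trivial action and coaction. Then $\HH^n(B,T)\cong\Ext^n(\one,T)$, where $\Ext$ is taken in the category ${}^B_B\YD(\cD)$ of Yetter--Drinfeld modules over $B$ in $\cD$.
\end{lemma}

\begin{proof}
Taking coinvariants is an equivalence from Hopf bimodules over $B$ to Yetter--Drinfeld modules \cite{bd}, and it sends $B\ot T$ to $T$. So we compute $\Ext^n(B,B\ot T)$ for Hopf bimodules. Let $P_r=B^{\ot(r+2)}$ be the bar resolution of $B$, with outer actions and codiagonal coactions. Let $I^s=B^{\ot(s+2)}\ot T$ be the cobar resolution of $B\ot T$, with diagonal actions and outer coactions.

The functor $X\mapsto B\ot X\ot B$ from bicomodules to Hopf bimodules is exact, and it is left adjoint to the exact forgetful functor. Hence $\Ext^n(P_r,I^s)$ equals $\Ext^n(B^{\ot r},I^s)$ for bicomodules. As a bicomodule $I^s$ is cofree on $B^{\ot s}\ot T$, and so it is injective, $\cD$ being semisimple. Therefore $\Ext^n(P_r,I^s)=0$ for $n>0$, and the bicomplex $\Hom(P_r,I^s)$ computes $\Ext^\bullet(B,B\ot T)$. Inserting units and applying counits in the outer factors identifies this bicomplex with $C^{r,s}(B,T)$.
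\end{proof}

\subsection{Bosonization without a grading}
A \emph{coquasi-bialgebra in $\cZ$}, in the sense of \cite{abm}, is a coalgebra $Q\in\cZ$ with coalgebra maps $m\colon Q\ot Q\to Q$ and $u\colon\one\to Q$ and a normalized convolution invertible morphism $\phi\colon Q^{\ot3}\to\one$, such that $u$ is a unit for $m$ and
\begin{gather}
m(\id\ot m)*\phi=\phi*m(m\ot\id),\label{assoc}\\
\phi(\id\ot\id\ot m)*\phi(m\ot\id\ot\id)=(\e\ot\phi)*\phi(\id\ot m\ot\id)*(\phi\ot\e).\label{pent}
\end{gather}
The left $Q$-comodules in $\cS$ form a monoidal category ${}^Q\cS$. It is the comodule category of an ordinary coquasi-bialgebra $Q\#\kk G$ on the space $Q\ot\kk G$. Up to equivalence, ${}^Q\cS$ does not change when $Q$ is twisted by a normalized invertible morphism $J\colon Q\ot Q\to\one$, that is, when $m$ and $\phi$ are replaced by
\begin{equation}\label{twist}
J*m*J^{-1}\quad\text{and}\quad(\e\ot J)*J(\id\ot m)*\phi*J^{-1}(m\ot\id)*(J^{-1}\ot\e).
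\end{equation}

Let $Q_n$ be the kernel of the iterated coproduct $Q\to(Q/u(\one))^{\ot(n+1)}$. We call $Q$ \emph{connected} if these subobjects exhaust $Q$. As usual they then form a coalgebra filtration, which is multiplicative because $m$ is a coalgebra map. Since $\phi$ is trivial on $Q_0^{\ot 3}$, the object $\gr Q$ is a connected graded Hopf algebra in $\cZ$, and $\gr(Q\#\kk G)=(\gr Q)\#\kk G$.

The following proposition extends a result of \cite{abm} on Hopf algebras. Its proof uses braided reconstruction as in \cite[Section 9.4]{m}.

\begin{proposition}\label{boson}
$M$ is twist equivalent to $Q\#\kk G$ for a connected coquasi-bialgebra $Q$ in $\cZ$.
\end{proposition}

\begin{proof}
Let $\cC$ be the category of finite-dimensional $M$-comodules. Its semisimple objects form $\cS$. Consider multilinear functors $F\colon\cC^n\to\cS$ which are exact in each variable. They are represented by $G$-graded projective modules over $(M^*)^{\ot n}$, and restriction to $\cS^n$ corresponds to passing to the top of such a module. Hence every multilinear functor $\cS^n\to\cS$ is a restriction, restriction is surjective on natural transformations, and its kernel on an endomorphism algebra is nilpotent.

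Regard the elements of $G$ as invertible objects. The group $G^{n+1}$ acts on the category of these functors, the tuple $(g_0,\dots,g_n)$ sending $F$ to
\[
(X_1,\dots,X_n)\longmapsto g_0\ot F(g_0^{-1}\ot X_1\ot g_1,\ \dots,\ g_{n-1}^{-1}\ot X_n\ot g_n)\ot g_n^{-1}.
\]
An equivariant structure on $F$ is a coherent way of moving objects of $\cS$ between adjacent arguments and out of the two ends. For $n=1$ it is the structure of an $\cS$-bimodule functor. Averaging over $G^{n+1}$ shows that restriction is also surjective on equivariant transformations.

Extend $\id_\cS$ to an exact functor on $\cC$ and form the direct sum of its translates under $G^2$. This functor is equivariant, and its restriction contains the bimodule functor $\id_\cS$ as a direct summand. Lifting the corresponding idempotent gives an exact bimodule functor $F\colon\cC\to\cS$ with $F|_\cS=\id_\cS$. It is faithful because it kills no simple object.

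The equivariant functors $F(X)\ot F(Y)$ and $F(X\ot Y)$ agree on $\cS^2$. So the identity lifts to an equivariant transformation $\tau_{X,Y}\colon F(X)\ot F(Y)\to F(X\ot Y)$, which is invertible by induction on length. After composing it with $\tau_{X,\one}^{-1}\ot\tau_{\one,Y}^{-1}$, we may assume that $\tau_{X,\one}$ and $\tau_{\one,Y}$ are identities.

The right adjoint $F'$ of $F$ is a bimodule functor, and the bimodule endofunctors of $\cS$ are the functors $W\ot-$ with $W\in\cZ$. Hence the comonad $FF'$ is $Q\ot-$ for a coalgebra $Q$ in $\cZ$. By the Barr--Beck theorem, $\cC\simeq{}^Q\cS$ as bimodule categories, with $F$ the forgetful functor. Every comodule embeds in some $Q\ot X$ with $X\in\cS$. Consequently, for $W\in\cZ$, equivariant transformations
\[
F(X_1)\ot\dots\ot F(X_n)\longrightarrow W\ot F(X_1)\ot\dots\ot F(X_n)
\]
correspond bijectively to morphisms $Q^{\ot n}\to W$ in $\cZ$. In one direction, evaluate at $X_i=Q$ and apply the counits. In the other, coact on each $F(X_i)$, move the copies of $Q$ to the left and apply the given morphism.

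Under this bijection, the coaction on $F(\one)$ gives $u$, the coaction on $F(X\ot Y)$ transported by $\tau$ gives $m$, and the associativity constraint of $\cC$ transported by $\tau$ gives $\phi$. The comodule axioms say that $u$ and $m$ are coalgebra maps. The colinearity of the constraint is \eqref{assoc}, the pentagon is \eqref{pent}, and the normalization of $\tau$ gives the unit axioms. Thus $\cC\simeq{}^Q\cS$ as tensor categories. Finally, the coaction on every simple object factors through $u$. So $(Q_n)$ is the socle filtration of the regular comodule, and $Q$ is connected.
\end{proof}

\subsection{A criterion for trivial liftings}

\begin{theorem}\label{crit}
If $\HH^3(R)=0$, then $M$ is twist equivalent to $\gr M=R\#\kk G$.
\end{theorem}

\begin{proof}
By Proposition \ref{boson} and Subsection 2.1, we may assume that $M=Q\#\kk G$ and $R=\gr Q$. As $\cZ$ is semisimple, we may split the filtration and identify $Q$ with $R$ as an object, compatibly with the unit and the counit. Write
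\[
m=\sum_{d\ge0}m_d,\qquad\Delta=\sum_{d\ge0}\Delta_d,\qquad\phi=\sum_{d\ge0}\phi_d,
\]
where the terms with index $d$ lower the degree by $d$. Then $m_0,\Delta_0$ are the structure maps of $R$, and $\phi_0=\e^{\ot3}$.

Let $d\ge1$ be minimal such that $z=(-\phi_d,m_d,\Delta_d)\in C^{3,0}(R)\oplus C^{2,1}(R)\oplus C^{1,2}(R)$ is nonzero. The unit and counit axioms show that $z$ is normalized. Take the components of degree $-d$ in the coassociativity of $\Delta$, in the compatibility of $m$ with $\Delta$, in \eqref{assoc} and in \eqref{pent}. They read
\[
\partial^c\Delta_d=0,\qquad\partial^h\Delta_d+\partial^cm_d=0,\qquad\partial^hm_d+\partial^c\phi_d=0,\qquad\partial^h\phi_d=0.
\]
So $\partial z=0$, and by hypothesis $z$ is the coboundary of a normalized cochain of degree $-d$. The space $C^{0,2}(R)=\Hom(\one,R\ot R)$ has no component of negative degree. Therefore
\[
z=\partial(\sigma+f)=(\partial^h\sigma,\ \partial^c\sigma+\partial^hf,\ -\partial^cf)
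\]
with $\sigma\in C^{2,0}(R)$ and $f\in C^{1,1}(R)$ normalized of degree $-d$.

Twist $Q$ by $J=\e\ot\e+\sigma$, and then transport the structure along the automorphism $\id+f$ of the underlying object. Neither operation affects the terms of index less than $d$. By \eqref{twist}, the first adds $\partial^h\sigma$ to $\phi_d$ and $-\partial^c\sigma$ to $m_d$. The second adds $-\partial^hf$ to $m_d$ and $\partial^cf$ to $\Delta_d$. So the terms of index $d$ now vanish as well. Terms of index greater than three times the top degree of $R$ are always zero. After finitely many steps we therefore reach $R$ with the trivial associator.
\end{proof}

\section{Cohomology of Nichols algebras of diagonal type}
In this section we verify the hypothesis of Theorem \ref{crit} in diagonal type. We keep the notation of Subsection 2.2 and assume that $\dim\cB_\chi<\infty$. Put
\[
\Rad\chi=\{\kappa\in\Lambda\mid\chi(\kappa,\kappa)=1\text{ and }\chi(\kappa,\beta)\chi(\beta,\kappa)=1\text{ for all }\beta\in\Lambda\}.
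\]
For $\kappa\in\Rad\chi$ the object $\kk_\kappa$ is transparent, and the quadratic form of $\chi$ is invariant under translation by $\kappa$.

\subsection{The degrees of an obstruction}
Let $\Sigma(\chi)=\Omega_3(\chi)\cup\{\beta-\alpha_k\mid\beta\in\Omega_2(\chi),\ 1\le k\le\theta\}$. All its elements have positive height.

\begin{lemma}\label{bound}
If $\kappa\in\Rad\chi$ and $\HH^3(\cB_\chi,\kk_\kappa)\ne0$, then $\kappa\in\Sigma(\chi)$ or $-\kappa\in\Sigma(\chi)$.
\end{lemma}

\begin{proof}
Filter the normalized complex by the height of the total degree of the arguments of a cochain. This filtration is finite in each cohomological degree. The terms of $\partial^h$ and $\partial^c$ given by the multiplication and the reduced coproduct of $\cB_\chi^+$ preserve the height. The terms given by the actions and the reduced coactions raise it strictly. So the associated graded complex is the complex of morphisms from the bar complex to the cobar complex tensored with $\kk_\kappa$. Its third cohomology vanishes unless $\kappa\in\Omega_r-\Omega_s$ for some $r,s$ with $r+s=3$.
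\end{proof}

\begin{lemma}\label{inv}
If $\kappa\in\Rad\chi$, then $s_i\kappa\in\Rad r_i\chi$ and $\HH^n(\cB_\chi,\kk_\kappa)\cong\HH^n(\cB_{r_i\chi},\kk_{s_i\kappa})$.
\end{lemma}

\begin{proof}
The first claim is clear. By the construction of the double, Yetter--Drinfeld modules over $\cB_\chi$ in $\cV_\chi$ are the finite-dimensional $\Lambda$-graded $U(\chi)$-modules on whose component of degree $\mu$ the elements $K_\beta$ and $L_\beta$ act by $\chi(\beta,\mu)$ and $\chi(\mu,\beta)^{-1}$. Explicitly, $E_j$ acts as $x_j$, and if the coaction is $v\mapsto1\ot v+\sum_jx_j\ot f_j(v)+\cdots$, then $F_j$ acts as $L_{\alpha_j}f_j$.

Transport such a module along the isomorphism of Theorem \ref{diag}(2), and give its component of degree $\mu$ the new degree $s_i\mu$. Since $r_i\chi(s_i\beta,s_i\mu)=\chi(\beta,\mu)$, this defines an equivalence between the Yetter--Drinfeld categories of $\cB_\chi$ and $\cB_{r_i\chi}$. It sends $\kk_0$ to $\kk_0$ and $\kk_\kappa$ to $\kk_{s_i\kappa}$. Now apply Lemma \ref{ext}.
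\end{proof}

\begin{lemma}\label{small}
Let $N$ be the order of $q_{ii}$, let $j\ne i$, and let $a\in\Z$.
\begin{enumerate}
\item If $a\alpha_i\in\Omega_2$, then $a=N$. If $a\alpha_i\in\Omega_3$, then $a=N+1$.
\item If $a\alpha_i+\alpha_j\in\Omega_2$, then $1\le a<N$ and $q_{ii}^{a-1}q_{ij}q_{ji}=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In degrees from $\Z\alpha_i$, the bar complex of $\cB_\chi$ is that of $\kk[x_i]/(x_i^N)$. The minimal resolution of $\kk$ over this algebra has the differentials $x_i,\ x_i^{N-1},\ x_i,\dots$.

(2) Put $y_t=(\ad x_i)^t(x_j)$. The elements $y_tx_i^n$ with $t,n\ge0$ form a basis of the tensor algebra in degrees from $\Z\alpha_i+\alpha_j$. Those with $t\le m_{ij}$ and $n<N$ form a basis of $\cB_\chi$ in these degrees, and the others vanish there. So the relations in these degrees follow from $x_i^N=0$ and $y_{m_{ij}+1}=0$. This gives $a=m_{ij}+1\le N$. By the quantum binomial formula, $y_N$ is a combination of $x_i^Nx_j$ and $x_jx_i^N$, so it is not a minimal relation. Hence $a<N$, and the last claim follows from \eqref{cartan}.
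\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{vanish}
If $\dim\cB_\chi<\infty$, then $\HH^3(\cB_\chi,\kk_\kappa)=0$ for all $\kappa\in\Rad\chi$.
\end{theorem}

\begin{proof}
Suppose not. By Lemmas \ref{bound} and \ref{inv}, every pair $(\chi',\kappa')$ obtained from $(\chi,\kappa)$ by successive reflections satisfies $\kappa'\in\pm\Sigma(\chi')$. The sign is that of the height of $\kappa'$. The sequence of reflections in Theorem \ref{diag}(1) reverses the height, so the sign changes at one of its steps. After renaming, we have an index $i$ and a pair $(\chi,\kappa)$ with
\begin{equation}\label{wall}
\kappa\in\Rad\chi,\qquad\kappa\in\Sigma(\chi),\qquad-s_i\kappa\in\Sigma(r_i\chi).
\end{equation}
We show that \eqref{wall} is impossible. Note that it is symmetric under $(\chi,\kappa)\leftrightarrow(r_i\chi,-s_i\kappa)$, and that $s_i$ changes only the $i$-th coordinate.

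\emph{Case 1: the $k$-th coordinate of $\kappa$ is nonzero for some $k\ne i$.} By the symmetry we may assume that it is negative. Since $\kappa\in\Sigma(\chi)$, this coordinate is $-1$ and $\kappa+\alpha_k\in\Omega_2(\chi)$. Thus $\Lambda=\Z\kappa\oplus\bigoplus_{l\ne k}\Z\alpha_l$. Let $\pi$ be the projection onto the second summand, and put $\chi'=\chi\circ(\pi\times\pi)$. As $\kappa\in\Rad\chi$, the bicharacters $\chi$ and $\chi'$ have the same quadratic form. So $\cB_{\chi'}$ is finite-dimensional and $\kappa+\alpha_k\in\Omega_2(\chi')$. But $\chi'(\kappa,-)=\chi'(-,\kappa)=1$, which contradicts Theorem \ref{diag}(3).

\emph{Case 2: $\kappa=a\alpha_i$.} Put $q=q_{ii}$ and let $N$ be its order. From $\kappa\in\Rad\chi$ we get $q^{a^2}=1$ and $(q_{ij}q_{ji})^a=1$ for all $j$. If $\kappa\in\Omega_3$ or $\kappa+\alpha_i\in\Omega_2$, then $a=N\pm1$ by Lemma \ref{small}(1). This gives $q^{a^2}=q\ne1$, a contradiction. Otherwise $\kappa+\alpha_j\in\Omega_2$ for some $j\ne i$. By Lemma \ref{small}(2), $1\le a<N$ and $q_{ij}q_{ji}=q^{1-a}$. Then $1=(q_{ij}q_{ji})^a=q^{a-a^2}=q^a$, which is again a contradiction.
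\end{proof}

\subsection{Return to twisted Yetter--Drinfeld modules}

\begin{definition}
An object $V\in\cZ(G,\Phi)$ is \emph{diagonalizable} if the fusion subcategory generated by $V$ admits a braided tensor functor to a pointed braided fusion category.
\end{definition}

If $G_V$ is abelian and $\dim\cB(V)<\infty$, then $V$ is diagonalizable. Indeed, by Theorem \ref{graded}(2), restriction to $G_V$ maps this subcategory into the pointed part of $\cZ(G_V,\Phi)$.

Let $F\colon\cD\to\cP$ be a functor as in the definition, and let $A$ be the abelian group of simple objects of $\cP$. Write $F(V)=X_1\oplus\dots\oplus X_\theta$ with $X_i\in A$, and define $\pi\colon\Lambda\to A$ by $\alpha_i\mapsto X_i$. Since $\Lambda$ is free, the pullback of the quadratic form of $\cP$ is the quadratic form of a bicharacter $\chi$ whose values are roots of unity. By the classification of pointed braided categories \cite{js}, $\pi$ is induced by a braided tensor functor $\cV_\chi\to\cP$. Braided tensor functors preserve the images of the quantum symmetrizers. So $\cB_\chi$ and $\cB(V)$ have the same image in $\cP$, degree by degree. In particular, one of them is finite-dimensional if and only if the other is.

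\begin{theorem}\label{rigid}
Let $M$ be a pointed Majid algebra over any finite group $G$, with diagram $R$ and diagonalizable infinitesimal braiding $V$. Then $R=\cB(V)$, $\HH^3(R)=0$, and $M$ is twist equivalent to $\cB(V)\#\kk G$.
\end{theorem}

\begin{proof}
Keep the notation above. The iterated coproduct embeds $R(n)$ in $V^{\ot n}$. So $R\in\cD$, and $F(R)$ is a coradically graded Hopf algebra in $\cP$. The category $\cP$ embeds in its center, which has the form $\cZ(A,\omega)$. By Theorem \ref{graded}(1), applied to $F(R)\#\kk A$, the algebra $F(R)$ is generated in degree one. As $F$ is exact and faithful, so is $R$. Thus $R=\cB(V)$.

We have $\ker\pi\subset\Rad\chi$. For each $\kappa\in\ker\pi$, identify the image of $\kk_\kappa$ in $\cP$ with $\one$. Then the functor $\cV_\chi\to\cP$ induces an isomorphism of bicomplexes
\[
\bigoplus_{\kappa\in\ker\pi}C^{r,s}(\cB_\chi,\kk_\kappa)\cong C^{r,s}(F(R)).
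\]
Hence $\HH^3(F(R))=0$ by Theorem \ref{vanish}.

Let $E\in\cD$ be the image of $\one$ under the right adjoint of $F$, with unit $\eta\colon\one\to E$ and counit $\epsilon\colon F(E)\to\one$. By rigidity, $g\mapsto(\id\ot\epsilon)F(g)$ is a bijection $\Hom_\cD(X,Y\ot E)\to\Hom_\cP(FX,FY)$, and it sends $f\ot\eta$ to $F(f)$. Since $\cD$ is semisimple, $\eta$ has a left inverse. Composing with it gives retractions
\[
\Hom_\cP(FX,FY)\longrightarrow\Hom_\cD(X,Y).
\]
They are natural in $X$ and $Y$, and they commute with tensoring on the left by identity morphisms from $\cD$. As $F$ is braided, they also commute with tensoring on the right. Hence they commute with $\partial^h$ and $\partial^c$, and $\HH^3(R)$ is a direct summand of $\HH^3(F(R))=0$. The last claim follows from Theorem \ref{crit}.
\end{proof}

\section{Nichols algebras over groups of odd order}
In this section we prove that a finite-dimensional Nichols algebra over a group of odd order has an abelian support group, whatever the associator. For trivial $\Phi$ this is a theorem of \cite{ahv}.

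\subsection{Two simple summands}
The next two lemmas are twisted versions of results in \cite{hs1}. For a detailed study of rank two in the twisted setting, see \cite{li2}.

\begin{lemma}\label{simple}
Let $U,W\in\cZ(G,\Phi)$ be simple, with $\dim\cB(U\oplus W)<\infty$. Then the image $I$ of $\id-c_{W,U}c_{U,W}$ is simple or zero.
\end{lemma}

\begin{proof}
We work with $\Z^2$-graded objects of $\cZ=\cZ(G,\Phi)$. Consider pairs $(X,Y)$ of simple objects whose degrees $\beta,\gamma$ form a basis of $\Z^2$ and for which $\cB(X\oplus Y)$ is finite-dimensional. The class of $\cB(X\oplus Y)$ in the commutative ring $K_0(\cZ)[\Z^2]$ has constant term $1$ and is supported in the cone spanned by $\beta$ and $\gamma$. So it has a formal logarithm. Let $\ell(X,Y)\in K_0(\cZ)\ot\mathbb{Q}$ be the coefficient of this logarithm in degree $(1,1)$. Put $\nu(a,b)=a-b$, and let $n(X,Y)\ge0$ be the maximum of $\nu$ on the degrees occurring in $\cB(X\oplus Y)$.

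Start with $U$ and $W$ in degrees $(1,0)$ and $(0,1)$. The image of $\id+c$ on $(U\ot W)\oplus(W\ot U)$ is isomorphic to $I\oplus(W\ot U)$. Hence $\ell(U,W)=[I]$.

As long as $\nu(\beta)>0>\nu(\gamma)$, replace $(X,Y)$ by the pair $(Y',X^*)$ of Theorem \ref{refl}. The logarithms of $[\cB(X)]$ and $[\cB(X^*)]$ are supported on $\Z\beta$, which does not contain $(1,1)$. So $\ell$ is unchanged. The number $n$ drops, because the maximum of $\nu$ is positive on $\cB(X)$ and zero on $\cB(X^*)$. The second member of the new pair again has $\nu<0$. After finitely many steps we therefore reach a pair with $\nu(\beta)\le0$ and $\nu(\gamma)<0$. For this pair $\ell(X,Y)=[X]$ if $\beta=(1,1)$, and $\ell(X,Y)=0$ otherwise.
\end{proof}

For the rest of this section $|G|$ is odd, $V\in\cZ(G,\Phi)$, and $\dim\cB(V)<\infty$.

\begin{lemma}\label{nilp}
If $g,h\in\supp V$ generate a nilpotent group, then $gh=hg$.
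\end{lemma}

\begin{proof}
Suppose that $H=\langle g,h\rangle$ is nilpotent and not abelian. Then $H/[H,H]$ is not cyclic, so $g$ and $h$ are not conjugate in $H$. Hence $V_H$ has a subobject $U\oplus W$ with $U,W$ simple, $U_g\ne0$ and $W_h\ne0$. The automorphism $c^2=c_{W,U}c_{U,W}$ permutes the spaces $U_a\ot W_b$ by conjugating the pair $(a,b)$ by $ab$. The length $l$ of the orbit of $(g,h)$ divides the order of $gh$, and $l\ne1$. So $l\ge3$. On the sum of the spaces in this orbit, the spectrum of $c^2$ is stable under multiplication by $l$-th roots of unity. Thus $c^2$ has at least two eigenvalues different from $1$. Both occur on the image of $\id-c^2$. By Schur's lemma this contradicts Lemma \ref{simple}.
\end{proof}

\subsection{Reduction modulo a prime}
Let $p$ be an odd prime and $\F$ an algebraic closure of $\F_p$. We need one fact about diagonal braidings over $\F$.

\begin{lemma}\label{ranktwo}
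Let $q,\zeta\in\F^\times$ have odd order, with $\zeta\ne1$. If the Nichols algebra over $\F$ with braiding matrix $\left(\begin{smallmatrix}q&\zeta\\1&1\end{smallmatrix}\right)$ is finite-dimensional, then $p=3$ and $q\zeta=1$.
\end{lemma}

\begin{proof}
Let $\chi$ be the corresponding bicharacter of $\Z^2$. The following facts hold over any field \cite[Chapters 10, 14 and 15]{hs2}. The real roots form a finite subset of $\Z^2$, stable under $-1$. Listed in the order of their arguments, they give a periodic sequence $(\beta_t)$ in which consecutive terms form a basis and
\[
\beta_{t-1}+\beta_{t+1}=a_t\beta_t.
\]
Here $a_t$ is the number $m_{12}$ of \eqref{cartan} for the matrix of $\chi$ in either of the bases $(\beta_t,-\beta_{t\pm1})$, and $a_{t\pm1}$ is the corresponding $m_{21}$. The standard basis is among these bases. Since $\zeta\neq1$, all $a_t$ are positive.

All values of $\chi$ have odd order, so none equals $-1$. Hence $a_t=1$ forces $q_{11}q_{12}q_{21}=1$ in the basis $(\beta_t,-\beta_{t-1})$. In that case $q_{11}$, $q_{22}$ and $q_{12}q_{21}$ are the same in both bases. Therefore
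\begin{equation}\label{ear}
a_t=1\quad\Longrightarrow\quad a_{t-1}=a_{t+1}.
\end{equation}

We claim that $(a_t)$ contains one of the strings $(1,1)$, $(2,1,2)$, $(3,1,3,1,3)$. Suppose that the first does not occur, and delete all $\beta_t$ with $a_t=1$. Consecutive remaining terms still form a basis. The two new neighbors of a remaining $\beta_t$ add up to $(a_t-e_t)\beta_t$, where $e_t\le2$ is the number of its deleted neighbors. For a remaining $\beta_t$ of maximal Euclidean length this gives $a_t-e_t\le1$. So either $a_t=2$ and $e_t\ge1$, or $a_t=3$ and $e_t=2$. The claim now follows from \eqref{ear}.

In each of the three cases the recursion shows that the root just after the string is the negative of the root just before it. So the root system is of type $A_2$, $B_2$ or $G_2$, and $\{m_{12},m_{21}\}$ is $\{1\}$, $\{1,2\}$ or $\{1,3\}$. In the standard basis, $m_{21}=p-1$ is even. Hence $p=3$ and $m_{12}=1$, which means that $q\zeta=1$.
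\end{proof}

The degeneration in the next proof follows the idea of \cite{hmv,ahv}. The additional observation is that the associator can be removed along the way.

\begin{lemma}\label{modp}
If $g\in\supp V$ normalizes a $p$-subgroup $P$ of $G$, then $H=P\langle g\rangle$ is nilpotent.
\end{lemma}

\begin{proof}
Enlarge $P$ to the Sylow $p$-subgroup of $H$. Then $H=P\rtimes C$, where $C$ is generated by the $p'$-part $z$ of $g$. We must show that $z$ centralizes $P$. The coset $Pz$ is stable under conjugation. So $W=\bigoplus_{h\in Pz}V_h$ is a nonzero object of $\cZ(H,\Phi)$, and $\dim\cB(W)<\infty$.

The prime-to-$p$ part of $H^3(H,\kk^\times)$ is inflated from $C$. It becomes trivial on the cyclic cover $\widehat C=\langle\hat z\rangle$ of $C$ of order $|C|^2$. The projection $P\rtimes\widehat C\to H$ maps $P\hat z$ bijectively and equivariantly onto $Pz$. So $W$ lifts to a Yetter--Drinfeld module over $P\rtimes\widehat C$ for the inflated cocycle, with the same braid group representations. We replace $C$ by $\widehat C$ and change the cocycle by a coboundary. We may then assume that all values of $\Phi$ on $H$ are roots of unity of $p$-power order. The order of $H$ is still odd.

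Now $W$ is a module over the twisted quantum double of $H$, a semisimple algebra whose nonzero structure constants are roots of unity. So $W$ is defined over a number field, and it has a stable lattice over the local ring at a prime above $p$. Modulo this prime $\Phi$ becomes trivial, and the quantum symmetrizers of large degree remain zero. We obtain an ordinary Yetter--Drinfeld module $\overline W\ne0$ over $\F H$, supported on $Pz$, with $\dim\cB(\overline W)<\infty$.

The Hopf algebra $\cB(\overline W)\#\F H$ has a split projection onto $\F C$. Its coinvariants form a finite-dimensional Hopf algebra $S$ in ${}^{\F C}_{\F C}\YD$, which is $\cB(\overline W)\#\F P$ as an algebra. Let $\mathfrak m$ be the augmentation ideal of $\F P$. The graded Hopf algebra $\bigoplus_n(S^+)^n/(S^+)^{n+1}$ is generated by
\[
U=S^+/(S^+)^2=\overline W/\mathfrak m\overline W\ \oplus\ \mathfrak m/\mathfrak m^2,
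\]
so it maps onto $\cB(U)$. Thus $\dim\cB(U)<\infty$. The first summand of $U$ has $C$-degree $z$, and it is nonzero because $\mathfrak m$ is nilpotent. Let $q$ be an eigenvalue of $z$ on it. The second summand has $C$-degree $1$, and it is the Frattini quotient of $P$ tensored with $\F$.

Suppose that $z$ does not centralize $P$. As its order is prime to $p$, it acts nontrivially on the Frattini quotient, and so it has an eigenvalue $\zeta\ne1$ on $\mathfrak m/\mathfrak m^2$. This action is defined over $\F_p$, so $\zeta^p\ne1$ is an eigenvalue too. Apply Lemma \ref{ranktwo} to the two resulting planes in $U$. It gives $p=3$ and $\zeta=q^{-1}=\zeta^3$. Hence $\zeta$ has order $2$, which is impossible since $|C|$ is odd.
\end{proof}

\subsection{The support group}
We use two facts about groups of odd order. They are solvable \cite{ft}. They are also $p$-stable \cite[Section 3.8]{go}: if such a group acts faithfully and irreducibly on an $\F_p$-space, then no element $g\ne1$ satisfies $(g-1)^2=0$ on that space.

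\begin{theorem}\label{odd}
If $|G|$ is odd, $V\in\cZ(G,\Phi)$ and $\dim\cB(V)<\infty$, then $G_V$ is abelian.
\end{theorem}

\begin{proof}
We may assume that $G=G_V$. By Lemma \ref{nilp} it suffices to show that $G$ is nilpotent. Suppose not, and let $Z\ne G$ be the last term of the upper central series. Let $N/Z$ be a minimal normal subgroup of $G/Z$. It is an elementary abelian $p$-group for some $p$. The group $N$ is nilpotent, so its Sylow $p$-subgroup $P$ is normal in $G$, and $P$ maps onto $N/Z$.

Since $G/Z$ has trivial center, some $g\in\supp V$ acts nontrivially on $N/Z$. By Lemma \ref{modp}, $P\langle g\rangle$ is nilpotent. By Lemma \ref{nilp}, $g$ commutes with $ugu^{-1}$, and hence with $ugu^{-1}g^{-1}$, for every $u\in P$. Thus $(g-1)^2=0$ on $N/Z$. This contradicts the $p$-stability of the image of $G$ in $\mathrm{GL}(N/Z)$.
\end{proof}

\section{Finite pointed quasi-quantum groups}
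We now combine the results of Sections 4 and 5.

\subsection{Classification results}

\begin{definition}
Let $G$ be a finite group, $\Phi$ a normalized $3$-cocycle on $G$, and $V\in\cZ(G,\Phi)$. The triple $(G,\Phi,V)$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item The group $G_V$ is abelian, and $V$ has a homogeneous basis $X_1,\dots,X_\theta$, of degrees $g_1,\dots,g_\theta$, such that $g_i\triangleright X_j=q_{ij}X_j$ for scalars $q_{ij}$.
\item The generalized Dynkin diagram with vertex labels $q_{ii}$ and edge labels $q_{ij}q_{ji}$ has no vertex labelled $1$, and each of its connected components with more than one vertex occurs in the tables of \cite{h1}.
\end{enumerate}
Two triples are \emph{equivalent} if some tensor equivalence $\Vect_G^\Phi\to\Vect_{G'}^{\Phi'}$ carries $V$ to an object isomorphic to $V'$.
\end{definition}

Such a tensor equivalence is given by an isomorphism $f\colon G\to G'$ and a $2$-cochain whose coboundary is the quotient of $\Phi$ and $f^*\Phi'$. The labels in (2) are automatically roots of unity. By \cite{h1}, condition (2) says precisely that the ordinary Nichols algebra with this diagram is finite-dimensional.

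\begin{theorem}\label{main}
For every admissible triple $(G,\Phi,V)$, the pointed Majid algebra $\cB(V)\#\kk G$ is finite-dimensional. Two of these algebras are twist equivalent if and only if their triples are equivalent.

Conversely, let $M$ be a finite-dimensional pointed Majid algebra with coradical $(\kk G,\Phi)$ and infinitesimal braiding $V$. Assume that $G$, or more generally $G_V$, is abelian or of odd order. Then $(G,\Phi,V)$ is admissible, and $M$ is twist equivalent to $\cB(V)\#\kk G$.
\end{theorem}

\begin{proof}
Under condition (1), the discussion preceding Theorem \ref{rigid} shows that $\dim\cB(V)<\infty$ if and only if (2) holds. Equivalent triples clearly give tensor equivalent comodule categories, and the converse was noted in Subsection 2.1.

Now let $M$ be given. Then $\dim\cB(V)<\infty$. If $G_V$ has odd order, it is abelian by Theorem \ref{odd}, applied in $\cZ(G_V,\Phi)$. So $G_V$ is abelian in both cases. By Theorem \ref{graded}(2), condition (1) holds and $V$ is diagonalizable. Hence (2) holds as well, and Theorem \ref{rigid} completes the proof.
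\end{proof}

\begin{corollary}
Consider the pointed finite tensor categories whose group of invertible objects is abelian or of odd order. These include all pointed finite tensor categories of odd Frobenius--Perron dimension.
\begin{enumerate}
\item Their tensor equivalence classes correspond bijectively to the equivalence classes of admissible triples $(G,\Phi,V)$ with $G$ abelian or of odd order.
\item There are only finitely many classes of any given Frobenius--Perron dimension.
\item Each of these categories is tensor generated by objects of length at most $2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The Frobenius--Perron dimension of the comodule category of $M$ is $\dim M=|G|\dim R$. This gives the first assertion, and (1) restates Theorem \ref{main}. For (2), the dimension bounds $|G|$ and $\dim V$, the group $H^3(G,\kk^\times)$ is finite, and $\cZ(G,\Phi)$ is a fusion category. For (3), the subcomodule $\one\oplus V$ of $\cB(V)$ is a sum of comodules of length at most $2$, and some tensor power of it maps onto $\cB(V)$. Every comodule embeds in $\cB(V)\ot X$ for a semisimple $X$.
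\end{proof}

A twist between two Hopf algebras is a Hopf $2$-cocycle. So Theorem \ref{main} contains the theorem of \cite{agi} that liftings over abelian groups are cocycle deformations, with a proof that does not compute the liftings.

\subsection{Examples}
We end with one example for each of the two classes of groups.

\begin{example}
Let $M$ be generated by an abelian group and skew-primitive elements $X_1,\dots,X_n$, linearly independent modulo the coradical, with $\Delta(X_i)=X_i\ot1+g_i\ot X_i$. Suppose that the relations $X_iX_j=q_{j,i}X_jX_i$ for $i\neq j$ hold modulo the first term $M_1$ of the coradical filtration. By Theorem \ref{main}, $M$ is twist equivalent to $\gr M$, where these relations hold exactly. In particular, every lifting of a quasi-quantum linear space of \cite[Theorem 5.3]{hy} is a twist of that space. This applies to all the algebras over $\Z_2\times\Z_2\times\Z_2$ in \cite[Corollary 5.7]{hy}.
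\end{example}

\begin{example}
Let $G=\Z_7\rtimes\Z_3$ be the nonabelian group of order $21$. Every $3$-cocycle on $G$ is cohomologous to one inflated from $\Z_3$. Suppose that $(G,\Phi,V)$ is admissible and $V\ne0$. Then $G_V=\Z_7$, and $V$ contains a vector of some degree $g\ne1$ on which $\Z_7$ acts by a character $\psi$. Its conjugates have types $(g^2,\psi^4)$ and $(g^4,\psi^2)$. With $q=\psi(g)$, these three vectors give a triangle with vertex labels $q$ and edge labels $q^{-1}$. Either $q=1$ or this diagram is of affine type $A_2^{(1)}$, and both are excluded. Hence every pointed finite tensor category with this group of invertible objects is semisimple.
\end{example}

\begin{remark}
The natural general statement is that every finite-dimensional pointed Majid algebra is twist equivalent to the bosonization of a Nichols algebra. We do not prove this. Theorems \ref{crit} and \ref{rigid} hold for all finite groups, so what remains is the case where $V$ is not diagonalizable, and then $G_V$ is nonabelian of even order. The method of Section 4 does not settle that case. For a simple object $V$ there is only one reflection, and we have no substitute for Lemma \ref{small}(1).
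\end{remark}

\begin{thebibliography}{99}

\bibitem{ahs} N. Andruskiewitsch, I. Heckenberger and H.-J. Schneider, The Nichols algebra of a semisimple Yetter--Drinfeld module, Amer. J. Math. 132 (2010).

\bibitem{ahv} N. Andruskiewitsch, I. Heckenberger and L. Vendramin, Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups, preprint (2024).

\bibitem{as} N. Andruskiewitsch and H.-J. Schneider, Lifting of quantum linear spaces and pointed Hopf algebras of order $p^3$, J. Algebra 209 (1998).

\bibitem{an1} I. Angiono, Basic quasi-Hopf algebras over cyclic groups, Adv. Math. 225 (2010).

\bibitem{an2} I. Angiono, On Nichols algebras of diagonal type, J. Reine Angew. Math. 683 (2013).

\bibitem{aam} I. Angiono, A. Ardizzoni and C. Menini, Cohomology and coquasi-bialgebras in the category of Yetter--Drinfeld modules, arXiv:1509.04844.

\bibitem{ag} I. Angiono and C. Galindo, Pointed finite tensor categories over abelian groups, Internat. J. Math. 28 (2017).

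\bibitem{agi} I. Angiono and A. Garc\'ia Iglesias, Liftings of Nichols algebras of diagonal type II. All liftings are cocycle deformations, Selecta Math. 25 (2019).

\bibitem{akm} I. Angiono, M. Kochetov and M. Mastnak, On rigidity of Nichols algebras, J. Pure Appl. Algebra 219 (2015); arXiv:1412.2147.

\bibitem{abm} A. Ardizzoni, M. Beattie and C. Menini, Gauge deformations for Hopf algebras with the dual Chevalley property, J. Algebra Appl. 11 (2012).

\bibitem{ap} A. Ardizzoni and A. Pavarin, Bosonization for dual quasi-bialgebras and preantipode, J. Algebra 390 (2013).

\bibitem{bd} Yu. Bespalov and B. Drabant, Hopf (bi-)modules and crossed modules in braided monoidal categories, J. Pure Appl. Algebra 123 (1998).

\bibitem{eg} P. Etingof and S. Gelaki, Liftings of graded quasi-Hopf algebras with radical of prime codimension, J. Pure Appl. Algebra 205 (2006).

\bibitem{egno} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, Tensor Categories, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

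\bibitem{ft} W. Feit and J. G. Thompson, Solvability of groups of odd order, Pacific J. Math. 13 (1963).

\bibitem{gs} M. Gerstenhaber and S. D. Schack, Bialgebra cohomology, deformations, and quantum groups, Proc. Nat. Acad. Sci. U.S.A. 87 (1990).

\bibitem{go} D. Gorenstein, Finite Groups, 2nd ed., Chelsea, 1980.

\bibitem{h1} I. Heckenberger, Classification of arithmetic root systems, Adv. Math. 220 (2009).

\bibitem{h2} I. Heckenberger, Lusztig isomorphisms for Drinfel'd doubles of bosonizations of Nichols algebras of diagonal type, J. Algebra 323 (2010).

\bibitem{hmv} I. Heckenberger, E. Meir and L. Vendramin, Finite-dimensional Nichols algebras of simple Yetter--Drinfeld modules (over groups) of prime dimension, Adv. Math. 444 (2024).

\bibitem{hs1} I. Heckenberger and H.-J. Schneider, Root systems and Weyl groupoids for Nichols algebras, Proc. Lond. Math. Soc. 101 (2010).

\bibitem{hs2} I. Heckenberger and H.-J. Schneider, Hopf Algebras and Root Systems, Math. Surveys Monogr. 247, Amer. Math. Soc., 2020.

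\bibitem{hlyy1} H.-L. Huang, G. Liu, Y. Yang and Y. Ye, Finite quasi-quantum groups of diagonal type, J. Reine Angew. Math. 759 (2020).

\bibitem{hlyy2} H.-L. Huang, G. Liu, Y. Yang and Y. Ye, On the classification of finite quasi-quantum groups over abelian groups, arXiv:2403.04455.

\bibitem{hy} H.-L. Huang and Y. Yang, Quasi-quantum linear spaces, arXiv:1508.05454.

\bibitem{js} A. Joyal and R. Street, Braided tensor categories, Adv. Math. 102 (1993).

\bibitem{li1} B. Li, Reflections of Nichols algebras in braided monoidal categories, arXiv:2611.08900.

\bibitem{li2} B. Li, Classification of finite-dimensional Nichols algebras of rank two in twisted Yetter--Drinfeld categories, arXiv:2609.09812.

\bibitem{m} S. Majid, Foundations of Quantum Group Theory, Cambridge Univ. Press, 1995.

\bibitem{ns} S.-H. Ng and P. Schauenburg, Central invariants and higher indicators for semisimple quasi-Hopf algebras, Trans. Amer. Math. Soc. 360 (2008).

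\bibitem{t} R. Taillefer, Cohomology theories of Hopf bimodules and cup-product, Algebr. Represent. Theory 7 (2004).

\bibitem{asc} On the Andruskiewitsch--Schneider conjecture, preprint, arXiv:2612.22198.

\end{thebibliography}

\end{document}
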